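\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[top=1.3in,bottom=1.5in,left=1.3in,right=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\even}{\mathrm{even}}
\newcommand{\odd}{\mathrm{odd}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ham}{Ham}
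\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\inc}{in}
\DeclareMathOperator{\pr}{pr}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Hamiltonian monodromy of Lagrangian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Hamiltonian monodromy problem asks which mapping classes of a Lagrangian submanifold are induced by Hamiltonian diffeomorphisms. We solve it for every orientable Lagrangian surface of genus at least two in every closed symplectic $4$-manifold: only the identity occurs. No exactness, monotonicity or rationality is assumed. The same surfaces are shown to satisfy the Arnold bound on transverse intersections and the $C^1$ Lagrangian flux conjecture. For an arbitrary Lagrangian torus we prove that the monodromy group is virtually cyclic, and we find the largest finite groups that occur.
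\end{abstract}
\maketitle

\section{Introduction}

Let $(X,\omega)$ be a closed symplectic $4$-manifold and let $L\subset X$ be a closed, connected, orientable Lagrangian surface of genus $g$. A Hamiltonian diffeomorphism that carries $L$ to itself restricts to a diffeomorphism of $L$. This defines a homomorphism
\[
\{\varphi\in\Ham(X,\omega)\mid \varphi(L)=L\}\to\pi_0(\Diff(L)),
\]
whose image $\mathcal H_L$ is the {\em Hamiltonian monodromy group} of $L$.

\begin{question}\label{q:mon}
What is $\mathcal H_L$?
\end{question}

Question \ref{q:mon} goes back to Chekanov \cite{Ch1} and M.-L. Yau \cite{Y}; see \cite[Question 1.1]{Po} for the general formulation. If $L$ is {\em weakly exact}, meaning that $\omega$ vanishes on $\pi_2(X,L)$, then $\mathcal H_L$ acts trivially on mod $2$ homology by Hu--Lalonde--Leclercq \cite{HLL}, and is in fact trivial by Porcelli \cite{Po}. Weak exactness forbids holomorphic disks, and it is a strong condition: it never holds when $X$ is simply connected. Once disks are present, $\mathcal H_L$ can be nontrivial and even infinite \cite{ASW,Br}. The work on surfaces in this setting has concentrated on tori that are monotone \cite{Y,On2,ASW}, are toric fibers \cite{Br,BK}, or lie in a uniruled manifold \cite{MW}.

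Our main theorem makes no assumption on $X$ or on the embedding. To state it, let $G_6\leqslant\GL_2(\Z)$ be the group of order $6$ that permutes the vectors $e_1,e_2,-e_1-e_2$, and let $G_4\leqslant\GL_2(\Z)$ be the group of diagonal matrices.

\begin{maintheorem}\label{thm:mon}
Let $L$ be a closed, connected, orientable Lagrangian surface of genus $g$ in a closed symplectic $4$-manifold.
\begin{itemize}
\item If $g\ne1$, then $\mathcal H_L$ is trivial.
\item If $g=1$, then every finite subgroup of $\mathcal H_L\leqslant\GL_2(\Z)$ is conjugate into $G_6$ or $G_4$. If $\mathcal H_L$ is infinite, it is conjugate into the group of upper triangular matrices.
\end{itemize}
In particular, $\mathcal H_L$ is virtually cyclic, and contains no Anosov or pseudo-Anosov class.
\end{maintheorem}

The groups $G_6$ and $G_4$ are the monodromy groups of the Clifford torus in $\CP^2$ and of the product of equators in the monotone $S^2\times S^2$ \cite{On2,ASW}, so neither can be made smaller. For monotone tori, the second assertion is due to Augustynowicz--Smith--Wornbard \cite{ASW}, who obtain finer information in that case. Mangolte--Welschinger \cite{MW} excluded Anosov classes when $X$ is uniruled. We do not decide exactly which of the subgroups permitted by Theorem \ref{thm:mon} are realized by tori.

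Two further problems about surfaces of higher genus are settled by the same method. The first is the Lagrangian form of the Arnold conjecture.

\begin{maintheorem}\label{thm:arnold}
Let $L\subset X$ be as in Theorem \ref{thm:mon}, with $g\ge2$. If $\varphi\in\Ham(X,\omega)$ and $\varphi(L)$ is transverse to $L$, then
\[
\#(L\cap\varphi(L))\ge 2g+2.
\]
\end{maintheorem}

This bound is sharp, whereas the intersection number alone gives $2g-2$. It was known when $L$ is weakly exact \cite{F1}, when $\varphi$ has small Hofer norm \cite{Ch2}, and when the Maslov class vanishes or $H_*(L;\mathbb Q)$ injects into $H_*(X;\mathbb Q)$ \cite{FOOO}.

The second problem is Ono's Lagrangian analogue of the flux conjecture \cite{On1}.

\begin{maintheorem}\label{thm:flux}
Let $L\subset X$ be as in Theorem \ref{thm:mon}, with $g\ge2$. Then $L$ has a Weinstein neighborhood in which the graphs of two closed $1$-forms are Hamiltonian isotopic in $X$ only if the forms are cohomologous. Moreover, the orbit $\Ham(X,\omega)\cdot L$ is $C^1$-closed in the space of Lagrangian submanifolds of $X$.
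\end{maintheorem}

Closedness of the orbit was known for unobstructed Lagrangians with vanishing Maslov class \cite{On1}, and under a rationality hypothesis \cite{ACLS}. It fails for some tori in every symplectic manifold of dimension at least six \cite{ACLS}.

Theorem \ref{thm:mon} depends on the isotopy being Hamiltonian. Let $\mathcal G_L\geqslant\mathcal H_L$ be the group of mapping classes induced by arbitrary isotopies through Lagrangian embeddings. Using a theorem of Banerjee--Salter \cite{BS}, we compute $\mathcal G_L$ in a family of examples and find that it has finite index in the mapping class group.

\begin{theorem}\label{thm:k3}
Let $X\subset\CP^3$ be a smooth quartic with a nonzero holomorphic $2$-form $\Omega$, and set $\omega=\operatorname{Re}\Omega$. Let $L\in|\mathcal O_X(r)|$ be a smooth curve, with $r\ge2$. Then $L$ is a Lagrangian surface of genus $2r^2+1$, and $\mathcal G_L$ is the stabilizer in the orientation-preserving mapping class group $\Mod(L)$ of the $r$-spin structure $\mathcal O_L(1)$.
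\end{theorem}

\begin{remark}
Orientability cannot be dropped from Theorem \ref{thm:mon}. The real locus of a toric surface whose polygon has $n\ge5$ sides is a nonorientable Lagrangian of Euler characteristic $4-n<0$. The elements of order two in the torus act on it by nontrivial involutions, and these are not isotopic to the identity.
\end{remark}

The proofs use Floer theory with coefficients in a group ring, as introduced in the exact and monotone settings in \cite{Su,Da,Ab,Ko}. In dimension four, a generic almost complex structure $J$ admits only disks of Maslov index at least two, so classical transversality is enough. The difficulty is that disk counts depend on $J$, and a Hamiltonian diffeomorphism $\varphi$ replaces $J$ by $\varphi_*J$. We never compare these counts directly. Instead we form the Floer complex of $L$ with itself, using a different $J$ on each copy and recording the homotopy classes of {\em both} boundary arcs of each strip. Whatever the two structures are, the result is a small deformation of a free resolution of the group ring $k[\pi_1(L)]$, regarded as a bimodule over itself. When $g\ge 2$, the leading term of a continuation isomorphism then supplies an element of $\pi_1(L)$ that conjugates $\varphi_*$ to the identity.

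\para{Outline of the paper} Section \ref{s:alg} contains algebraic preliminaries. Sections \ref{s:disks} and \ref{s:floer} set up the Floer complex, and Section \ref{s:local} computes its leading term. Section \ref{s:higher} treats $g\ge2$ and proves Theorems \ref{thm:arnold} and \ref{thm:flux}. Section \ref{s:tori} treats tori. Theorem \ref{thm:mon} is proved in Section \ref{s:proof}. Theorem \ref{thm:k3} is proved in Section \ref{s:k3}, by an argument independent of the rest of the paper.

\section{Algebraic preliminaries}\label{s:alg}

\subsection{Novikov completions}
Let $k$ be a field. For a $k$-vector space $V$, write
\[
\widehat V=\Big\{\sum_{i\ge0}v_iT^{\lambda_i}\ \Big|\ v_i\in V,\ \lambda_i\in\R,\ \lambda_0<\lambda_1<\cdots,\ \lambda_i\to\infty\Big\}.
\]
If $v_0\ne0$, such a series has {\em valuation} $\lambda_0$ and {\em leading coefficient} $v_0$. We write $\val$ for the valuation; $\widehat V$ is complete with respect to it. Linear maps extend to completions coefficient by coefficient. The {\em Novikov field} is $\Lambda=\widehat k$, and $\Lambda_0$ is its subring of elements of nonnegative valuation.

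For a group $G$, the completion $\widehat{k[G]}$ is a ring with an augmentation to $\Lambda$. In particular, the rank of a free module is well defined, and a surjection of free modules cannot increase rank. If $\val(z)>0$, then $1+z$ is a unit.

\begin{lemma}\label{l:hpl}
Let $(V,d)$ be a $\Z/2$-graded complex of $k[G]$-modules which is the direct sum of a contractible complex and a module $H$ in even degree. Let $\inc:H\to V$ and $\pr:V\to H$ be the inclusion and projection. Let $\partial=d+e$ be an odd $\widehat{k[G]}$-linear differential on $\widehat V$, where $e$ raises valuations by at least some $\delta>0$. Then there are mutually inverse $\widehat{k[G]}$-linear homotopy equivalences
\[
\inc':(\widehat H,0)\to(\widehat V,\partial),\qquad \pr':(\widehat V,\partial)\to(\widehat H,0)
\]
such that $\inc'-\inc$ and $\pr'-\pr$ raise valuations by at least $\delta$.
\end{lemma}
\begin{proof}
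Choose a $k[G]$-linear homotopy $K$ with $1-\inc\circ\pr=dK+Kd$. The operators $1+Ke$ and $1+eK$ are inverted by convergent geometric series. By the homological perturbation lemma \cite{Cr}, the maps $\inc'=(1+Ke)^{-1}\inc$ and $\pr'=\pr(1+eK)^{-1}$ are inverse homotopy equivalences, where $\widehat H$ carries the differential $\pr'\circ e\circ\inc$. This differential is odd and $H$ is even, so it vanishes.
\end{proof}

\subsection{Surface groups}
Fix a closed oriented surface $\Sigma$ of genus $g\ge1$, with universal cover $\widetilde\Sigma$ and deck group $\pi$. Set
\[
A=\widehat{k[\pi]},\qquad R=\widehat{k[\pi\times\pi]}.
\]
Modules are left modules, and $R$-modules are regarded as $A$-modules through the first factor. The group $\pi\times\pi$ is left-orderable, so its group algebra has no zero divisors \cite{CR}. Comparing leading coefficients shows that $R$ has no zero divisors.

If $g\ge2$, every nontrivial element of $\pi$ has cyclic centralizer, and hence has an infinite conjugacy class. Consequently the center of $A$ is $\Lambda$. We will need one further consequence.

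\begin{lemma}\label{l:inner}
Let $g\ge2$ and let $\alpha$ be an automorphism of $\pi$. Suppose that some nonzero $u\in k[\pi]$ satisfies $\gamma u=u\,\alpha(\gamma)$ for all $\gamma\in\pi$. Then $\alpha$ is inner.
\end{lemma}
\begin{proof}
The support $S$ of $u$ is finite and is preserved by each map $s\mapsto\gamma s\,\alpha(\gamma)^{-1}$. Hence the finite set $\{s's^{-1}\mid s,s'\in S\}$ is invariant under conjugation, and so equals $\{1\}$. Thus $S=\{s\}$, and $\alpha(\gamma)=s^{-1}\gamma s$.
\end{proof}

\begin{convention}\label{c:signs}
Either $k$ has characteristic $2$, or else $k=\C$ and $\Sigma$ is a torus. In the first case all counts are taken mod $2$, and every diffeomorphism of $\Sigma$ is called {\em allowed}. In the second case, moduli spaces are oriented as in \cite[Chapter 8]{FOOO} using the translation-invariant spin structure on $\Sigma$, and the {\em allowed} diffeomorphisms are those that preserve orientation. These preserve the spin structure, since they are isotopic to linear maps. Signs are needed only for the statements about tori.
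\end{convention}

\section{Holomorphic disks on Lagrangian surfaces}\label{s:disks}

All almost complex structures are $\omega$-compatible. Let $L\subset X$ be a closed orientable Lagrangian surface, and let $\mu$ denote the Maslov index, which takes even values.

\begin{definition}
An almost complex structure $J$ is {\em regular} for $L$ if all simple $J$-holomorphic spheres, and all simple $J$-holomorphic disks with boundary on $L$, are Fredholm regular, and the evaluation map on simple spheres with one marked point is transverse to $L$. A point of $L$ is {\em good} for such a $J$ if it lies on no $J$-sphere with $c_1=1$, and is a regular value of the boundary evaluation map on simple disks with $\mu=2$.
\end{definition}

For any finite set $F\subset L$, a generic $J$ is regular and has every point of $F$ good, by the usual transversality theory for simple curves \cite{MS,BC}. For a fixed regular $J$, the good points have full measure by Sard's theorem.

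We use the decomposition theorem of Lazzarini \cite{La} (see also \cite{BC}) in the following form. {\em For every nonconstant $J$-disk $u$ with boundary on $L$, there are simple $J$-disks $u_i$ and positive integers $m_i$ with $[u]=\sum m_i[u_i]$ in $H_2(X,L)$; if $u$ is not simple, then $\sum m_i\ge2$.}

\begin{lemma}\label{l:positive}
Let $J$ be regular for $L$. Every nonconstant $J$-sphere has $c_1\ge1$, and every nonconstant $J$-disk has $\mu\ge2$. If equality holds, the sphere or disk is simple.
\end{lemma}
\begin{proof}
Since $\dim X=4$, the spaces of unparametrized simple spheres and disks are manifolds of dimensions $2c_1-2$ and $\mu-1$. When they are nonempty, we get $c_1\ge1$ and $\mu\ge1$, and hence $\mu\ge2$ by parity. A nonconstant sphere covers a simple one, and Lazzarini's theorem handles general disks.
\end{proof}

As in Seidel's treatment of K3 surfaces \cite{Se2}, we make the almost complex structure part of the data attached to a Lagrangian.

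\begin{definition}
A {\em brane} is a pair $B=(\iota,J)$, where $\iota:\Sigma\to X$ is a Lagrangian embedding and $J$ is regular for $\iota(\Sigma)$. For a symplectomorphism $\varphi$, set $\varphi B=(\varphi\iota,\varphi_*J)$.
\end{definition}

Given a brane $B$ and a good point $x$, define
\[
W_{B,x}=\sum_u\pm T^{\omega(u)}[\partial u]\in\widehat{k[\pi_1(\Sigma,x)]}.
\]
The sum is over disks with $\mu=2$ and a boundary marked point sent to $x$.

\begin{lemma}\label{l:central}
The sum $W_{B,x}$ converges, and determines a central element $W_B\in A$ that is independent of $x$.
\end{lemma}
\begin{proof}
Fix an area bound $\lambda$. By Lemma \ref{l:positive} and Gromov compactness, there are finitely many spheres with $c_1=1$ and area at most $\lambda$. They meet $L=\iota(\Sigma)$ in a finite set $P$. Again by Lemma \ref{l:positive}, a Gromov limit of disks with $\mu=2$ has just one nonconstant component, which is a disk with $\mu=2$ or a sphere with $c_1=1$. The evaluation map on the $2$-manifold of marked disks with $\mu=2$ and area at most $\lambda$ is therefore proper over $L\setminus P$. This proves convergence.

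Every homotopy class of paths between good points $x,x'$ has a representative that misses $P$ and is transverse to the evaluation map. Its preimage is a compact $1$-manifold. Counting boundary points shows that change of basepoint along the path takes $W_{B,x}$ to $W_{B,x'}$, up to terms of valuation greater than $\lambda$. As $\lambda$ is arbitrary, they correspond exactly. The case $x=x'$ gives centrality.
\end{proof}

We call $W_B$ the {\em potential} of $B$. It may depend on $J$, but $W_{\varphi B}=W_B$ by definition.

\section{The Floer complex of a pair of branes}\label{s:floer}

This section adapts the monotone Floer complex \cite{Oh1,Sh,Ko} to branes. We take as known the standard transversality, compactness, gluing and orientation theory for strips \cite{F1,FHS,Oh1,Se1}. Monotonicity is normally used to bound areas and to control bubbles. The first use is made unnecessary by Novikov coefficients, and we give the arguments that replace the second.

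\subsection{The differential}
Two branes $B_0=(\iota_0,J_0)$ and $B_1=(\iota_1,J_1)$, with images $L_0$ and $L_1$, are in {\em general position} if $L_0$ is transverse to $L_1$ and every intersection point is good for both branes. For such a pair, a generic path $\bJ=(J_t)_{t\in[0,1]}$ from $J_0$ to $J_1$ has the following properties.
\begin{enumerate}
\item[(G1)] All finite-area solutions $u:\R\times[0,1]\to X$ of $\partial_su+J_t\partial_tu=0$ with $u(\cdot,i)\in L_i$ are Fredholm regular. We call these solutions {\em strips}.
\item[(G2)] Every nonconstant $J_t$-sphere has $c_1\ge1$.
\item[(G3)] No $J_t$-sphere with $c_1=1$ meets $L_0\cap L_1$.
\end{enumerate}
Property (G2) holds because the simple spheres of a generic path form a manifold of dimension $2c_1-1$. Property (G3) holds because those with $c_1=1$ sweep out a set of dimension $3$.

Let $V$ be the $k$-vector space spanned by the pairs $(\tilde x_0,\tilde x_1)\in\widetilde\Sigma\times\widetilde\Sigma$ whose projections satisfy $\iota_0(x_0)=\iota_1(x_1)$. It is a free $k[\pi\times\pi]$-module of rank $\#(L_0\cap L_1)$, and is $\Z/2$-graded by the signs of the intersections. Set $CF(B_0,B_1)=\widehat V$, and define an odd $R$-linear map by
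\[
\partial(\tilde x_0,\tilde x_1)=\sum_u\pm T^{\omega(u)}(\tilde y_0,\tilde y_1).
\]
Here $u$ ranges over the strips of index one leaving $\iota_0(x_0)$, modulo translation, and $\tilde y_i$ is the endpoint of the lift of the boundary arc $u(\cdot,i)$ that starts at $\tilde x_i$.

\begin{proposition}\label{p:curv}
The map $\partial$ is well defined, and $\partial^2$ is multiplication by the central element
\begin{equation}\label{e:curv}
w=\pm W_{B_0}\otimes1\pm1\otimes\overline{W}_{B_1}\in R.
\end{equation}
The bar denotes inversion in $\pi$, and the two signs depend only on orientation conventions.
\end{proposition}
\begin{proof}
Consider a Gromov limit of strips of bounded area. A disk bubble on $L_i$ is $J_i$-holomorphic. By Lemma \ref{l:positive} and (G2), every bubble contributes at least $2$ to the total index. By (G1), every nonconstant strip contributes at least $1$. Hence there are finitely many strips of index one below each area bound, and $\partial$ is well defined.

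A sequence of strips of index two can degenerate only to a once-broken strip, or to a constant strip at some $x\in L_0\cap L_1$ with a single bubble of index two. By (G3), this bubble is a disk. It is simple, and is transversely cut out subject to passing through $x$, since $x$ is good. These are precisely the ends that occur for monotone Lagrangians of minimal Maslov number two, and the gluing theorem of \cite[Addendum]{Oh1} applies; see \cite[Section 2]{Sh} for signs. The area and the homotopy classes of the two boundary arcs are constant on each component of the moduli space. The broken strips therefore sum to $\partial^2$, and the disks sum to \eqref{e:curv}. The inversion appears because $\R\times\{1\}$ runs against the boundary orientation.
\end{proof}

We call $w$ the {\em curvature}. Chain maps and homotopies between complexes with the same curvature are defined by the usual formulas.

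\subsection{Invariance}

\begin{proposition}\label{p:inv}
Let $\varphi\in\Ham(X,\omega)$, and suppose that $(B_0,B_1)$ and $(B_0,\varphi B_1)$ are in general position. For any generic paths, $CF(B_0,B_1)$ and $CF(B_0,\varphi B_1)$ have the same curvature and are homotopy equivalent as $\Z/2$-graded complexes of $R$-modules.
\end{proposition}
\begin{proof}
The curvatures agree because $W_{\varphi B_1}=W_{B_1}$. Let $\varphi_t$ be a Hamiltonian isotopy from the identity to $\varphi$. The substitution $u(s,t)\mapsto\varphi_t^{-1}(u(s,t))$ turns strips for $(B_0,\varphi B_1)$ into solutions of Floer's equation with a Hamiltonian term and with boundary on $(L_0,L_1)$. The path of almost complex structures in this equation runs from $J_0$ to $J_1$. We can therefore compare the two complexes by continuation maps, and compare their composites with the identity by homotopies, using almost complex structures that equal $J_0$ along $t=0$ and $J_1$ along $t=1$. Solutions are weighted by their topological energy and by the lifts of their boundary arcs. The topological energy differs from the geometric energy by a bounded amount, so Gromov compactness applies below each bound on the exponent of $T$.

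The moduli spaces involved have dimension at most one. It remains to show that for generic data their Gromov limits contain no bubbles; we argue as in \cite{HS}. The almost complex structure depends on $m\le3$ real parameters, namely $s$, $t$ and possibly a homotopy parameter. Simple spheres form manifolds of dimension $2c_1-2+m$, so all spheres have $c_1\ge0$. Disk bubbles are $J_0$- or $J_1$-holomorphic, and have $\mu\ge2$. A disk bubble, or a sphere bubble with $c_1>0$, would thus leave the principal component in a moduli space of negative dimension.

By (G2), a sphere with $c_1=0$ cannot form on a component that breaks off at an end, nor at the boundary. It would have to be attached at an interior point of the principal component. The underlying simple spheres sweep out a subset of codimension $4$ in the product of the parameter space with $X$. The graphs of the principal components sweep out a subset of dimension at most $3$. For generic data these subsets are disjoint.

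Thus only breaking occurs. The counts of rigid solutions define matrices over $R$, and the one-dimensional spaces give the chain map and homotopy identities.
\end{proof}

For branes that are not in general position, $CF(B_0,B_1)$ will denote the homotopy type of $CF(B_0,\psi B_1)$, where $\psi$ is any Hamiltonian diffeomorphism that puts them in general position. We need this only for branes with the same image, and in that case $\psi$ is constructed in Section \ref{s:local}.

\begin{lemma}\label{l:reparam}
Let $f$ be an allowed diffeomorphism of $\Sigma$, with a lift $\tilde f$ inducing the automorphism $f_*$ of $\pi$. There is a $\Lambda$-linear isomorphism of complexes
\[
CF(B_0,(\iota_1f,J_1))\to CF(B_0,(\iota_1,J_1))
\]
that takes the action of $(\gamma_0,\gamma_1)$ to that of $(\gamma_0,f_*\gamma_1)$. It preserves the grading if $f$ preserves orientation.
\end{lemma}
\begin{proof}
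Send $(\tilde x_0,\tilde x_1)$ to $(\tilde x_0,\tilde f(\tilde x_1))$. The two differentials count the same strips, and the signs agree by Convention \ref{c:signs}.
\end{proof}

\section{The local model}\label{s:local}

We now compute the leading term of the Floer complex of two branes with the same embedding. The separation of strips by area is the one used in local Floer homology \cite{Oh2}. What matters here is that it does not require $J_0=J_1$.

\begin{proposition}\label{p:local}
Let $B_0=(\iota,J_0)$ and $B_1=(\iota,J_1)$ be branes. There is a complex $D$ of free $k[\pi]$-modules, with generators $x_-$ in degree $0$, $x_1,\dots,x_{2g}$ in degree $1$, and $x_+$ in degree $2$, such that the following hold.
\begin{enumerate}
\item $D$ is homotopy equivalent over $k[\pi]$ to the cellular chain complex of $\widetilde\Sigma$.
\item Let $(V,d)=k[\pi\times\pi]\otimes_{k[\pi]}D$, where $\pi$ is embedded diagonally. Then $CF(B_0,B_1)$ is represented by $(\widehat V,d+e)$, where all entries of the matrix $e$ have positive valuation.
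\end{enumerate}
\end{proposition}
\begin{proof}
Identify a neighborhood of $L=\iota(\Sigma)$ with a disk bundle in $T^*\Sigma$, and let $U$ be a smaller open disk bundle. Choose a Morse function $h:\Sigma\to[0,1]$ with $2g+2$ critical points, all good for both $J_0$ and $J_1$. Cutting off the pullback of $h$ outside $U$ gives a Hamiltonian flow $\psi_\epsilon$ which, near $L$ and for small $\epsilon$, translates the fibers by $\epsilon\,dh$. It fixes the critical points, so $B_0$ and $\psi_\epsilon B_1$ are in general position for small $\epsilon>0$.

\para{Step 1: Small strips stay near $L$} Fix any path $\bJ^\circ$ from $J_0$ to $J_1$. We claim that there is $\delta>0$ such that, for all small $\epsilon$ and all paths $\bJ$ that are $C^\infty$-close to $\bJ^\circ$, every strip for $(L,\psi_\epsilon(L))$ of area at most $\delta$ lies in $U$.

If not, there are $\epsilon_n\to0$, paths $\bJ_n\to\bJ^\circ$, and strips $u_n$ with areas tending to zero such that $u_n(0,t_n)\notin U$ for some $t_n$. No bubble can form, so a subsequence converges on compact sets to a solution of zero energy. This is a constant map to $L$, which is a contradiction.

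Extend $\bJ|_U$ to $T^*\Sigma$, continuously in $\bJ$, so that it is fixed and of contact type outside a compact set. By the maximum principle, the same argument applies in $T^*\Sigma$. Decrease $\delta$ so that the claim holds there as well.

\para{Step 2: The leading term} Take $\epsilon<\delta/4$ small, and choose a generic path $\bJ$ from $J_0$ to $(\psi_\epsilon)_*J_1$ close to $\bJ^\circ$. Call a strip in $X$ {\em thin} if its area is at most $\delta$. By Stokes' theorem, a strip in $T^*\Sigma$ from $x$ to $y$ has area $\epsilon|h(x)-h(y)|<\delta/4$. By Step 1, the thin strips in $X$ are exactly the strips in $T^*\Sigma$.

Projection to $\Sigma$ gives a homotopy between the two boundary arcs of a thin strip. Hence the thin strips preserve the span of the diagonal lifts $(\tilde x,\tilde x)$. Let $D$ be this span, with the differential that counts thin strips without weights. It is the Floer complex of the zero section in $T^*\Sigma$ with coefficients in $k[\pi]$, and is graded by the Morse index of $h$ or $-h$, according to convention. By continuation in $T^*\Sigma$ and Floer's comparison of strips with gradient lines \cite{F2} (see also \cite{Da,Ab}), it is homotopy equivalent to the Morse complex of $\widetilde\Sigma$. This proves (1).

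Rescale each generator $x$ by $T^{\pm\epsilon h(x)}$, with the sign chosen so that every thin strip has weight $T^0$. Every other strip then has weight $T^\lambda$ with $\lambda>3\delta/4$. This proves (2).
\end{proof}

We normalize the $\Z/2$-grading so that $x_\pm$ are even. Write the differential of $D$ as
\begin{equation}\label{e:D}
dx_i=p_i\,x_-,\qquad dx_+=\sum_iq_i\,x_i,\qquad p_i,q_i\in k[\pi].
\end{equation}
Since $\widetilde\Sigma\cong\R^2$, the homology of $D$ is the trivial module $k$ in degree $0$. By Poincar\'e duality, the cohomology of $\Hom_{k[\pi]}(D,k[\pi])$ is the trivial module $k$ in degree $2$. In particular, the $p_i$ generate the augmentation ideal of $k[\pi]$ as a left ideal, and the $q_i$ generate it as a right ideal.

\section{$g\ge2$: intersections and flux}\label{s:higher}

Throughout this section, $g\ge2$ and $k=\F_2$. A Lagrangian surface of genus $g$ has self-intersection $2g-2\ne0$, so its homology class has infinite order.

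\subsection{The Floer bimodule}

\begin{lemma}\label{l:flat}
If the embeddings of two branes are homologous, then the curvature of their Floer complex is zero.
\end{lemma}
\begin{proof}
By Lemma \ref{l:central}, both potentials lie in the center $\Lambda$ of $A$. Hence $w\in\Lambda$. If $w\ne0$, then $\partial$ is an isomorphism between the even and odd parts. These then have equal rank, so the algebraic intersection number is zero, a contradiction.
\end{proof}

\begin{proposition}\label{p:bimod}
Let $B_0=(\iota,J_0)$ and $B_1=(\iota,J_1)$ be branes, and let $C=CF(B_0,B_1)$.
\begin{enumerate}
\item The odd homology groups of $C$ and of $\Hom_R(C,R)$ vanish.
\item There is an isomorphism of $A$-modules $H_\even(C)\cong A$ under which each $(1,\gamma^{-1})\in\pi\times\pi$ acts as right multiplication by an element $\sigma(\gamma)\in A$ with
\[
\val(\sigma(\gamma)-\gamma)>0.
\]
\end{enumerate}
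\end{proposition}
\begin{proof}
Use the model $(\widehat V,d+e)$ of Proposition \ref{p:local}. It has zero curvature by Lemma \ref{l:flat}. Since $k[\pi\times\pi]$ is free over the diagonal subring, $(V,d)$ is a free resolution of the permutation module on the cosets of the diagonal. This is the module
\[
H=k[\pi],\qquad(\gamma_0,\gamma_1)\cdot z=\gamma_0\,z\,\gamma_1^{-1}.
\]
Over the first factor $k[\pi]$, every term of the finite exact sequence $0\to V_2\to V_1\to V_0\to H\to0$ is free. The sequence therefore splits, and Lemma \ref{l:hpl} applies with $G=\pi$. It gives $H_\odd(C)=0$ and $H_\even(C)\cong\widehat H=A$.

The action of $(1,\gamma^{-1})$ commutes with that of $A$. It is therefore right multiplication by the element
\[
\sigma(\gamma)=\pr'\big((1,\gamma^{-1})\cdot\inc'(1)\big).
\]
Up to terms of positive valuation, this equals $\pr((1,\gamma^{-1})\cdot\inc(1))=\gamma$. This proves (2).

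Finally, $\Hom_R(C,R)$ is a deformation of the same kind of the dual of $(V,d)$, whose cohomology lies in degree $2$. Lemma \ref{l:hpl}, with $G$ trivial, shows that its odd homology vanishes.
\end{proof}

\subsection{Intersections}

\begin{proof}[Proof of Theorem \ref{thm:arnold}]
Choose a brane $B$ with image $L$ for which all points of $L\cap\varphi(L)$ and of $\varphi^{-1}(L)\cap L$ are good. Then $(B,\varphi B)$ is in general position. Let $C=CF(B,\varphi B)$, and let $n_0$ and $n_1$ be the ranks of its even and odd parts. By Proposition \ref{p:inv}, $C$ is homotopy equivalent to the local model for $CF(B,B)$. Applying the augmentation $R\to\Lambda$ and taking Euler characteristics gives
\[
n_1-n_0=2g-2>0.
\]

Write $\partial_0:C_\even\to C_\odd$ and $\partial_1:C_\odd\to C_\even$ for the two parts of $\partial$. If $\partial_1=0$, then Proposition \ref{p:bimod}(1) forces $\partial_0$ to be surjective, contradicting $n_1>n_0$. So $\partial_1\ne0$. The same argument for the dual complex gives $\partial_0\ne0$. In particular $n_0\ge1$.

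Suppose that $n_0=1$, and let $x$ be the even generator. Then $\partial_0x\ne0$, and there is some $y$ with $\partial_1y=zx$ for a nonzero $z\in R$. Since $R$ has no zero divisors and $C_\odd$ is free, we get $\partial^2y=z\,\partial_0x\ne0$. This contradicts Lemma \ref{l:flat}. Hence $n_0\ge2$ and $n_1\ge2g$.
\end{proof}

\subsection{Flux}
Fix an embedding $\iota$ with image $L$, a Weinstein neighborhood, and a linear choice of closed $1$-forms $\alpha_a$ representing the classes $a\in H^1(\Sigma;\R)$. For small $a$, let $\iota_a$ parametrize the graph $L_a$ of $\alpha_a$. As in Ono's work \cite{On1}, we distinguish these graphs by a vanishing theorem of Morse--Novikov type.

\begin{proposition}\label{p:flux}
There is a neighborhood of $0$ in $H^1(\Sigma;\R)$ such that, for distinct $a$ and $b$ in it, $L_a$ and $L_b$ are not Hamiltonian isotopic.
\end{proposition}
\begin{proof}
Fix a brane $B=(\iota,J)$, and fix the data $h,\delta,\epsilon,\bJ,D$ from the proof of Proposition \ref{p:local} for the pair $(B,B)$. Write $\psi=\psi_\epsilon$. For small $a$ and $b$, choose branes $B_a=(\iota_a,J_a)$ and $B_b=(\psi\iota_b,J_b)$ in general position, together with a generic path $\bJ'$, such that $\bJ'$ is close to $\bJ$. The intersection points lie over the zeros of
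\[
\beta=\alpha_b-\alpha_a+\epsilon\,dh,
\]
and are small perturbations of the critical points of $h$. We keep the names $x_\pm,x_i$ for their diagonal lifts. Let $C=CF(B_a,B_b)$, which has zero curvature by Lemma \ref{l:flat}.

\para{Step 1: The differential} Consider a sequence of strips of index one and area at most $\delta$, for data $(a,b,\bJ')$ converging to $(0,0,\bJ)$. By the index count in Proposition \ref{p:curv}, a subsequence converges, without breaking or bubbling, to a thin strip of index one. There are finitely many of these, they are regular, and their areas are less than $\delta/4$. The implicit function theorem now shows that, for all data close to $(0,0,\bJ)$, the strips of index one and area at most $\delta$ correspond bijectively to the thin strips of index one. They lie in $U$, and they carry the same labels $(\gamma,\gamma)\in\pi\times\pi$.

Such a strip, from a generator $x$ to $(\gamma,\gamma)y$, has area $\pm\int\beta$ along its projection to $\Sigma$, where the sign is independent of the strip. Let $F$ be a primitive of $\pm\beta$ on $\widetilde\Sigma$, and let $\kappa=\pm(b-a)\in\Hom(\pi,\R)$. The area is then $\kappa(\gamma)+F(y)-F(x)$. For small $a$ and $b$, we have $|F(y)-F(x)|<\delta/2$ for all generators $x,y$. Replace each generator $x$ by $T^{F(x)}x$, and define a ring homomorphism
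\[
\theta:k[\pi]\to R,\qquad\theta(\gamma)=T^{\kappa(\gamma)}(\gamma,\gamma).
\]
In the new basis, the matrix of $\partial$ is the image under $\theta$ of the matrix \eqref{e:D}, plus terms of valuation greater than $\delta/2$.

\para{Step 2: If $a\ne b$, then $H_\even(C)=0$} Fix a finite symmetric generating set $S$ of $\pi$. For $\gamma\in S$, write $1-\gamma=\sum_ir_{\gamma,i}\,p_i$ in $k[\pi]$. For any fixed nonzero $z\in k[\pi]$, the valuation of $\theta(z)$ tends to $0$ with $\kappa$. So for small $a$ and $b$, we have $|\val\theta(z)|<\delta/2$ for each nonzero $z$ among the $r_{\gamma,i}$ and the $q_i$.

Some $q_i$ is nonzero, and it follows that $\partial x_+\ne0$. As $R$ has no zero divisors, $\partial$ is injective on $Rx_+$.

Since $\kappa\ne0$, there is $\gamma\in S$ with $\kappa(\gamma)>0$. The coefficient of $x_-$ in $\partial\big(\sum_i\theta(r_{\gamma,i})x_i\big)$ is
\[
1-T^{\kappa(\gamma)}(\gamma,\gamma)+(\text{terms of positive valuation}),
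\]
which is a unit. Every even cycle is therefore homologous to a cycle in $Rx_+$, and such a cycle is zero.

\para{Step 3: Conclusion} Suppose that $\varphi(L_b)=L_a$ for some Hamiltonian $\varphi$. Then $\varphi\psi^{-1}B_b=(\iota_af,J')$ for some diffeomorphism $f$ and some regular $J'$. The embeddings $\iota_af$ and $\iota_a$ are homologous, so $f$ preserves orientation. By Proposition \ref{p:inv}, Lemma \ref{l:reparam} and Proposition \ref{p:bimod}(2), we have $H_\even(C)\cong A\ne0$. Hence $a=b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flux}]
If a closed form $\beta$ is $C^0$-small, then its class $a$ is small. Linear interpolation from $\beta$ to $\alpha_a$ is an exact Lagrangian isotopy inside the Weinstein neighborhood, so the graph of $\beta$ is Hamiltonian isotopic to $L_a$. The first assertion now follows from Proposition \ref{p:flux}.

Suppose that Hamiltonian images of $L$ converge in the $C^1$ topology to a Lagrangian $L'$. They are eventually graphs of closed forms $\beta_n\to0$ on $L'$. By the first assertion applied to $L'$, the classes $[\beta_n]$ are eventually constant, and hence zero. So $L'$ is Hamiltonian isotopic to $L$.
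\end{proof}

\section{$g=1$: symmetries of the potential}\label{s:tori}

Now let $\Sigma$ be a torus, so that $\pi\cong\Z^2$, and let $k$ be $\C$ or $\overline{\F}_2$. For monotone tori, the monodromy preserves the potential and fixes its critical points; this is the method of \cite{On2,ASW}. In general the potential changes with $J$ by wall-crossing \cite{Au,FOOO}. We will read the required change of coordinates from the Floer complex itself, which has the Koszul form found for tori by Cho--Hong--Lau \cite{CHL}.

\subsection{Changes of coordinates}
Let $\TT=\Hom(\pi,\Lambda_0^\times)\cong(\Lambda_0^\times)^2$. Each $\xi\in\TT$ has a reduction $\bar\xi\in\Hom(\pi,k^\times)$. Elements of $A$ and $R$ define functions on $\TT$ and $\TT\times\TT$, which can be differentiated term by term. A map $\TT\to\TT$ is {\em analytic} if its coordinates are units in the ring $A_0=\{z\in A\mid\val z\ge0\}$. Analytic maps are closed under composition.

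For a pair of branes, write the curvature \eqref{e:curv} as
\[
w(\xi,\eta)=W(\xi)+W'(\eta),
\]
where $W=\pm W_{B_0}$. When $w(\xi,\eta)=0$, evaluating the matrix of $\partial$ at $(\xi,\eta)$ gives a complex of $\Lambda$-vector spaces. Its homology $HF(\xi,\eta)$ depends only on the homotopy type of $CF(B_0,B_1)$.

\begin{proposition}\label{p:graph}
Let $B_0=(\iota,J_0)$ and $B_1=(\iota f,J_1)$ be branes, with $f$ allowed. There is an analytic map $\Psi:\TT\to\TT$, with analytic inverse and with reduction $\bar\xi\mapsto(\bar\xi\circ f_*)^{-1}$, such that the following hold.
\begin{enumerate}
\item $w(\xi,\Psi(\xi))=0$ for all $\xi$.
\item If $w(\xi,\eta)=0$ and $\eta\ne\Psi(\xi)$, then $HF(\xi,\eta)=0$.
\item If $\xi$ is a critical point of $W$, then $HF(\xi,\Psi(\xi))\ne0$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{l:reparam}, we may assume that $f$ is the identity. In the model of Proposition \ref{p:local}, write
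\[
\partial x_-=\sum_ia_ix_i,\qquad\partial x_i=P_i\,x_-+b_i\,x_+,\qquad\partial x_+=\sum_iQ_i\,x_i,
\]
where $i=1,2$. The equation $\partial^2=w$ gives
\begin{equation}\label{e:koszul}
\sum_ia_iP_i=w,\qquad\sum_ib_iQ_i=w,\qquad\sum_iP_iQ_i=0.
\end{equation}

Modulo a positive power of $T$, we have $P_i(\xi,\eta)=p_i(\xi\eta)$. The Laurent polynomials $p_1,p_2$ generate the augmentation ideal. So their only common zero is the trivial character, and their Jacobian is invertible there. By Hensel's lemma over the $T$-adically complete ring $A_0$, the equations $P_1=P_2=0$ have an analytic solution $\eta=\Psi(\xi)$ that reduces to $\bar\xi^{-1}$. Any zero $(\xi,\eta)\in\TT\times\TT$ has $\bar\eta=\bar\xi^{-1}$, so the uniqueness part of Hensel's lemma over $\Lambda_0$ shows that the zero set is exactly the graph of $\Psi$. Solving for $\xi$ instead gives an analytic inverse. Along the graph, the partial differentials $d_\xi P_1$ and $d_\xi P_2$ are linearly independent.

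The same statements hold for $Q_1,Q_2$, with a possibly different graph. Differentiating the last equation of \eqref{e:koszul} at a zero of $(P_1,P_2)$ gives $\sum_iQ_i\,d_\xi P_i=0$, so $Q_1=Q_2=0$ there. Hence the two graphs coincide.

Assertion (1) follows from the first equation of \eqref{e:koszul}. Away from the graph, some $P_i$ and some $Q_i$ are nonzero. So $\partial$ has rank at least two on a space of dimension four, which proves (2). At a point of the graph, differentiating the first two equations of \eqref{e:koszul} gives
\[
\sum_ia_i\,d_\xi P_i=dW(\xi)=\sum_ib_i\,d_\xi Q_i.
\]
If $dW(\xi)=0$, then all $a_i$ and $b_i$ vanish at this point. Thus $\partial=0$ there, which proves (3).
\end{proof}

\subsection{Fixed points}
Fix a brane $B=(\iota,J)$ with image $L$. Regard $\mathcal H_L$ as a group of automorphisms of $\pi$, and write $\pi$ additively.

\begin{lemma}\label{l:Phi}
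For each allowed $f\in\mathcal H_L$, there is an analytic map $\Phi_f:\TT\to\TT$ with reduction $\bar\xi\mapsto\bar\xi\circ f$ which satisfies $W_B\circ\Phi_f=W_B$ and fixes every critical point of $W_B$.
\end{lemma}
\begin{proof}
Let $\varphi$ be a Hamiltonian diffeomorphism inducing $f$. Apply Proposition \ref{p:graph} to the pairs $(B,B)$ and $(B,\varphi B)$, obtaining maps $\Psi_1$ and $\Psi_2$. Set $\Phi_f=\Psi_1^{-1}\Psi_2$, which has the required reduction. By Proposition \ref{p:inv}, the two pairs have the same curvature and the same groups $HF(\xi,\eta)$. Assertion (1) for each pair gives
\[
W(\Phi_f(\xi))=-W'(\Psi_2(\xi))=W(\xi).
\]
If $\xi$ is critical, then $HF(\xi,\Psi_2(\xi))\ne0$ by (3) for the second pair. By (2) for the first pair, $\Psi_2(\xi)=\Psi_1(\xi)$.
\end{proof}

\begin{proposition}\label{p:lattice}
Let $f,f'\in\mathcal H_L$, with $\det(f-1)\ne0$. Suppose either that $f$ and $f'$ both preserve orientation, or that $\det(f-1)$ is odd. Then
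\[
(f'-1)\pi\subset(f-1)\pi.
\]
\end{proposition}
\begin{proof}
Take $k=\C$ in the first case and $k=\overline\F_2$ in the second. Then $f$ and $f'$ are allowed, and $\det(f-1)$ is nonzero in $k$. Let $\zeta\in\Hom(\pi,k^\times)$ be trivial on $(f-1)\pi$. It is a fixed point of the reduction of $\Phi_f$, and the derivative there is the transpose of $f$, which does not have $1$ as an eigenvalue.

By Hensel's lemma, $\zeta$ lifts to a fixed point $\xi\in\TT$ of $\Phi_f$ at which $d\Phi_f-1$ is invertible. Differentiating $W_B\circ\Phi_f=W_B$ gives $dW_B(\xi)\circ(d\Phi_f-1)=0$, so $\xi$ is a critical point of $W_B$. By Lemma \ref{l:Phi}, $\xi$ is also fixed by $\Phi_{f'}$. Reducing, we find that $\zeta$ is trivial on $(f'-1)\pi$. The order of $\pi/(f-1)\pi$ is invertible in $k$, so the characters $\zeta$ separate its elements. The result follows.
\end{proof}

\section{Proof of Theorem \ref{thm:mon}}\label{s:proof}

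\para{Genus zero} A Lagrangian sphere has self-intersection $-2$. A diffeomorphism of $X$ isotopic to the identity therefore cannot reverse its orientation, and so $\mathcal H_L$ is trivial.

\para{Genus at least two} Take $k=\F_2$, and let $B=(\iota,J)$ be a brane with image $L$. Let $\varphi$ be a Hamiltonian diffeomorphism with $\varphi\iota=\iota f$. Set $B'=(\iota,\varphi_*J)$; this is a brane, since $\varphi(L)=L$. Proposition \ref{p:bimod} identifies the homology of each of $CF(B,B)$ and $CF(B,B')$ with $A$. Denote the corresponding right multipliers by $\sigma(\gamma)$ and $\sigma'(\gamma)$.

Since $\varphi B=(\iota f,\varphi_*J)$, Proposition \ref{p:inv} and Lemma \ref{l:reparam} give an $A$-linear isomorphism between these two homology modules, which takes the action of $(1,\gamma^{-1})$ to that of $(1,f_*\gamma^{-1})$. This isomorphism is right multiplication by a nonzero element $u\in A$, and
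\[
\sigma(\gamma)\,u=u\,\sigma'(f_*\gamma)\qquad\text{for all }\gamma\in\pi.
\]
Let $u_0\in k[\pi]$ be the leading coefficient of $u$. Comparing leading coefficients gives
\[
\gamma\,u_0=u_0\,f_*(\gamma)\qquad\text{for all }\gamma\in\pi.
\]
By Lemma \ref{l:inner}, $f_*$ is inner. Hence $f$ is homotopic to the identity, and therefore isotopic to the identity \cite[Chapter 1]{FM}.

\para{Genus one} Let $\mathcal H^+=\mathcal H_L\cap\SL_2(\Z)$. We first claim that every $f\in\mathcal H^+$ has trace $2$, $-1$ or $-2$. Suppose that $f$ has trace $t\ne\pm2$. Then
\[
\det(f-1)=2-t,\qquad\det(f^2-1)=(2-t)(2+t)\ne0.
\]
Proposition \ref{p:lattice} gives $(f-1)\pi\subset(f^2-1)\pi$. Comparing indices in $\pi$, we get $|2+t|=1$, so $t$ is $-1$ or $-3$. If $t=-3$, then $f^2$ has trace $7$, which the same argument has just excluded. This proves the claim.

Suppose that $\mathcal H_L$ is infinite. Torsion subgroups of $\SL_2(\Z)$ are finite, so $\mathcal H^+$ has an element of infinite order, necessarily of trace $\pm2$. After conjugation, its square is $v=\left(\begin{smallmatrix}1&n\\0&1\end{smallmatrix}\right)$ with $n\ne0$. For $f=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathcal H^+$, the trace of $v^mf$ is $a+d+mnc$. This is bounded in $m$, so $c=0$. Thus $\mathcal H^+$ preserves exactly one line. Since $\mathcal H_L$ normalizes $\mathcal H^+$, it preserves the same line, and so is upper triangular.

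Finally, let $G\leqslant\mathcal H_L$ be finite, and set $G^+=G\cap\SL_2(\Z)$. We use the classical description of the finite subgroups of $\GL_2(\Z)$. The group $G^+$ is cyclic. Its order is $1$, $2$ or $3$, because elements of orders $4$ and $6$ have traces $0$ and $1$. Every element of $G\setminus G^+$ is conjugate either to $\operatorname{diag}(1,-1)\in G_4$ or to the matrix in $G_6$ that exchanges $e_1$ and $e_2$. This settles the case $|G^+|=1$.

If $|G^+|=2$, then $-1\in G$. By Proposition \ref{p:lattice}, the orientation-preserving elements of $\mathcal H_L$ are congruent to $1$ mod $2$. We must prove the same for an orientation-reversing element $f'\in G$, which is not allowed over $\C$. We do so by comparing two potentials.

Take $k=\C$, and let $\varphi$ induce $f'$. Choose the parametrization of $L$ and adjust $\varphi$ by a Hamiltonian isotopy preserving $L$, so that $f'$ is linear. The signs in Sections \ref{s:disks} and \ref{s:floer} are determined by the $\mathrm{Pin}$ structures of the branes together with their $\Z/2$-gradings, and reversing an orientation while keeping the $\mathrm{Pin}$ structure is the shift operation \cite[Section 11]{Se1}. It leaves the Floer complex unchanged up to a shift of grading and an overall sign on $\partial$. The $\mathrm{Pin}$ structure defined by a translation-invariant framing is preserved by every linear diffeomorphism, including $f'$ (compare \cite[Section 2.1]{ASW}). Hence Lemma \ref{l:reparam} holds for $f'$ up to this shift and sign. Neither affects $\partial^2$ or the vanishing of the groups $HF(\xi,\eta)$, so Proposition \ref{p:graph} and Lemma \ref{l:Phi} also hold for $f'$. The proof of Proposition \ref{p:lattice} with $f=-1$ now gives $(f'-1)\pi\subset2\pi$. Thus $f'$ is conjugate to $\operatorname{diag}(1,-1)$, and $G$ is conjugate into $G_4$.

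If $|G^+|=3$, we may assume that $G^+$ is generated by the element $\rho\in G_6$ that permutes $e_1,e_2,-e_1-e_2$ cyclically. Its normalizer in $\GL_2(\Z)$ is $\{\pm1\}\times G_6$. Since $\det(\rho-1)=3$ is odd, Proposition \ref{p:lattice} shows that all of $G$ acts trivially on $\pi/(\rho-1)\pi\cong\Z/3$. The group $G_6$ acts trivially on this quotient and $-1$ does not. Hence $G\leqslant G_6$. \qed

\section{Lagrangian isotopies in a K3 surface}\label{s:k3}

An {\em $r$-spin structure} on a surface $L$ is a class in the first cohomology of its unit cotangent bundle, with coefficients in $\Z/r$, that takes the value $1$ on a fiber. An $r$-th root of the canonical bundle determines such a class, through the covering given by the $r$-th power map. There are finitely many $r$-spin structures, so the stabilizer $\Mod(L)[\mathfrak s]$ of any one of them has finite index. See \cite[Section 3]{Sa} for these facts.

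We use the following case of \cite[Theorem B]{BS}. {\em Let $X$ be a smooth quartic surface and let $r\ge2$. The monodromy group of the family of smooth curves in $|\mathcal O_X(r)|$ is $\Mod(L)[\mathfrak s]$, where $\mathfrak s$ is the $r$-spin structure $\mathcal O_L(1)$.}

\begin{proof}[Proof of Theorem \ref{thm:k3}]
The form $\Omega$ vanishes on every complex curve. So the smooth members of $|\mathcal O_X(r)|$ are Lagrangian for $\omega$, and they have genus $2r^2+1$ by adjunction. A loop of smooth members is a Lagrangian isotopy, which gives $\Mod(L)[\mathfrak s]\leqslant\mathcal G_L$.

For the reverse containment, write $L=\{s=0\}$. Extracting an $r$-th root of $s$ in $\mathcal O_X(1)$ defines a cyclic covering of $X\setminus L$, and so a class $c\in H^1(X\setminus L;\Z/r)$ with value $1$ on the meridian. Since $X$ is simply connected, the meridian generates $H_1(X\setminus L)$. Thus $c$ is the only class with this property.

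Let $\nu\cong\mathcal O_L(r)$ be the normal bundle of $L$. Contraction with $\Omega$ identifies $\nu$ with the canonical bundle, and taking real parts turns this into the isomorphism $\nu\cong T^*L$ given by contraction with $\omega$. Under this isomorphism, the restriction of $c$ to the boundary of a tubular neighborhood is $\mathfrak s$.

Now let $\iota_t:L\to X$ be Lagrangian embeddings, with $\iota_0$ the inclusion and $\iota_1=\iota_0f$. Extend them to a smooth ambient isotopy $F_t$. As $[L]\ne0$, the map $f$ preserves orientation. So $F_1$ preserves the oriented meridian, and hence preserves $c$. Contraction with $\omega$ identifies the normal bundle of $\iota_t$ with $T^*L$, continuously in $t$. The normal derivatives of the $F_t$ thus form a path of bundle automorphisms of $T^*L$ starting at the identity. It follows that the normal derivative of $F_1$, regarded as a self-map of $\nu\cong T^*L$, is isotopic to the cotangent lift of $f$. Therefore $f$ preserves $\mathfrak s$.
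\end{proof}

\begin{remark}
The flux of a loop of Lagrangians lies in $H^1(L;\R)$, and is additive on loops whose monodromy acts trivially on $H_1(L)$. Commutators of such loops have zero flux. In Theorem \ref{thm:k3}, the group $\mathcal G_L$ meets the Torelli group in a nonabelian subgroup. So there are loops of Lagrangians with zero flux and nontrivial monodromy, and by Theorem \ref{thm:mon} none of them is homotopic to a Hamiltonian one. See \cite{BCL} for a general study of flux and monodromy of Lagrangian loops.
\end{remark}

\begin{thebibliography}{FOOO}

\bibitem[Ab]{Ab} M. Abouzaid, {\em Nearby Lagrangians with vanishing Maslov class are homotopy equivalent}, Invent. Math. 189 (2012).

\bibitem[ACLS]{ACLS} M. S. Atallah, J.-P. Chass\'e, R. Leclercq and E. Shelukhin, {\em Weinstein exactness of nearby Lagrangians and related questions}, arXiv:2410.04158.

\bibitem[ASW]{ASW} M. Augustynowicz, J. Smith and J. Wornbard, {\em Homological Lagrangian monodromy for some monotone tori}, arXiv:2201.10507.

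\bibitem[Au]{Au} D. Auroux, {\em Mirror symmetry and T-duality in the complement of an anticanonical divisor}, J. G\"okova Geom. Topol. 1 (2007).

\bibitem[BS]{BS} I. Banerjee and N. Salter, {\em Monodromy and vanishing cycles for complete intersection curves}, arXiv:2408.06479.

\bibitem[BC]{BC} P. Biran and O. Cornea, {\em Quantum structures for Lagrangian submanifolds}, arXiv:0708.4221.

\bibitem[Br]{Br} J. Brendel, {\em Hamiltonian classification of toric fibres and symmetric probes}, arXiv:2302.00334.

\bibitem[BCL]{BCL} J. Brendel, J.-P. Chass\'e and R. Leclercq, {\em The Lagrangian flux-monodromy morphism}, arXiv:2607.13900.

\bibitem[BK]{BK} J. Brendel and J. Kim, {\em Lagrangian split tori in $S^2\times S^2$ and billiards}, arXiv:2502.03324.

\bibitem[Ch1]{Ch1} Yu. Chekanov, {\em Lagrangian tori in a symplectic vector space and global symplectomorphisms}, Math. Z. 223 (1996).

\bibitem[Ch2]{Ch2} Yu. Chekanov, {\em Lagrangian intersections, symplectic energy, and areas of holomorphic curves}, Duke Math. J. 95 (1998).

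\bibitem[CHL]{CHL} C.-H. Cho, H. Hong and S.-C. Lau, {\em Localized mirror functor constructed from a Lagrangian torus}, J. Geom. Phys. 136 (2019).

\bibitem[CR]{CR} A. Clay and D. Rolfsen, {\em Ordered groups and topology}, Amer. Math. Soc., 2016.

\bibitem[Cr]{Cr} M. Crainic, {\em On the perturbation lemma, and deformations}, arXiv:math/0403266.

\bibitem[Da]{Da} M. Damian, {\em Floer homology on the universal cover, Audin's conjecture and other constraints on Lagrangian submanifolds}, Comment. Math. Helv. 87 (2012).

\bibitem[FM]{FM} B. Farb and D. Margalit, {\em A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem[F1]{F1} A. Floer, {\em Morse theory for Lagrangian intersections}, J. Differential Geom. 28 (1988).

\bibitem[F2]{F2} A. Floer, {\em Witten's complex and infinite-dimensional Morse theory}, J. Differential Geom. 30 (1989).

\bibitem[FHS]{FHS} A. Floer, H. Hofer and D. Salamon, {\em Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. 80 (1995).

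\bibitem[FOOO]{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, {\em Lagrangian intersection Floer theory: anomaly and obstruction}, Amer. Math. Soc. and International Press, 2009.

\bibitem[HS]{HS} H. Hofer and D. Salamon, {\em Floer homology and Novikov rings}, The Floer memorial volume, Birkh\"auser, 1995.

\bibitem[HLL]{HLL} S. Hu, F. Lalonde and R. Leclercq, {\em Homological Lagrangian monodromy}, Geom. Topol. 15 (2011).

\bibitem[Ko]{Ko} M. Konstantinov, {\em Higher rank local systems in Lagrangian Floer theory}, arXiv:1701.03624.

\bibitem[La]{La} L. Lazzarini, {\em Relative frames on $J$-holomorphic curves}, J. Fixed Point Theory Appl. 9 (2011).

\bibitem[MW]{MW} F. Mangolte and J.-Y. Welschinger, {\em Do uniruled six-manifolds contain Sol Lagrangian submanifolds?}, Int. Math. Res. Not. (2012).

\bibitem[MS]{MS} D. McDuff and D. Salamon, {\em $J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

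\bibitem[Oh1]{Oh1} Y.-G. Oh, {\em Floer cohomology of Lagrangian intersections and pseudo-holomorphic disks I}, Comm. Pure Appl. Math. 46 (1993); Addendum, ibid. 48 (1995).

\bibitem[Oh2]{Oh2} Y.-G. Oh, {\em Floer cohomology, spectral sequences, and the Maslov class of Lagrangian embeddings}, Int. Math. Res. Not. (1996).

\bibitem[On1]{On1} K. Ono, {\em A question analogous to the flux conjecture concerning Lagrangian submanifolds}, Proceedings of the G\"okova Geometry-Topology Conference 2007.

\bibitem[On2]{On2} K. Ono, {\em Some remarks on Lagrangian tori}, J. Fixed Point Theory Appl. 17 (2015).

\bibitem[Po]{Po} N. Porcelli, {\em Families of relatively exact Lagrangians, free loop spaces and generalised homology}, arXiv:2202.09677.

\bibitem[Sa]{Sa} N. Salter, {\em Monodromy and vanishing cycles in toric surfaces}, Invent. Math. 216 (2019).

\bibitem[Se1]{Se1} P. Seidel, {\em Fukaya categories and Picard--Lefschetz theory}, Eur. Math. Soc., 2008.

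\bibitem[Se2]{Se2} P. Seidel, {\em Homological mirror symmetry for the quartic surface}, Mem. Amer. Math. Soc. 236 (2015).

\bibitem[Sh]{Sh} N. Sheridan, {\em On the Fukaya category of a Fano hypersurface in projective space}, Publ. Math. Inst. Hautes \'Etudes Sci. 124 (2016).

\bibitem[Su]{Su} M. Sullivan, {\em $K$-theoretic invariants for Floer homology}, Geom. Funct. Anal. 12 (2002).

\bibitem[Y]{Y} M.-L. Yau, {\em Monodromy and isotopy of monotone Lagrangian tori}, Math. Res. Lett. 16 (2009).

\end{thebibliography}
\end{document}
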